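\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\begin{document}

\noindent\parbox{4in}{\small Algebraic Geometry / Number Theory\\
G\'eom\'etrie alg\'ebrique / Th\'eorie des nombres}

\begin{center}\large\bf
Uniform Batyrev--Manin bounds\\ over all fields of bounded degree
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
{\bf Abstract.} The Lang--Vojta conjecture says that the integral points of a variety of log general type are not Zariski dense. We deduce from it the Batyrev--Manin upper bound $B^{a(X)+\varepsilon}$ for every projective variety $X$, uniformly over all varieties of bounded degree in $\PP^N$ and all number fields of bounded degree. We also deduce that a plane curve of positive genus and height $H$ has $O(H^\varepsilon)$ integer points.

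\begin{center}\normalsize\bf
Bornes de Batyrev--Manin uniformes\\ sur tous les corps de degr\'e born\'e
\end{center}

{\bf R\'esum\'e.} De la seule non-densit\'e des points entiers pr\'edite par Lang et Vojta, on d\'eduit la majoration de Batyrev--Manin pour toute vari\'et\'e projective. Dans un espace projectif donn\'e, la borne ne d\'epend de la vari\'et\'e et du corps de nombres que par leurs degr\'es.}

\bigskip

The conjecture of Lang and Vojta \cite{lang,vojta}, which we need only over $\Q$, is the following statement.

\begin{quote}
{\bf (LV)} Let $S$ be a finite set of primes and $\mathcal W$ a quasi-projective scheme over $\Z[1/S]$. If $V\subset\mathcal W_\Q$ is closed, geometrically integral, of positive dimension and of log general type, then $V\cap\mathcal W(\Z[1/S])$ is not Zariski dense in $V$.
\end{quote}

Caporaso, Harris and Mazur \cite{chm} found that the projective case bounds the number of rational points on all curves of a given genus $g\ge2$. Abramovich \cite{abr} made the bound uniform over quadratic and cubic extensions, and Pacelli \cite{pac} over extensions of any bounded degree. For higher dimensions see \cite{av,fib}. These results concern varieties of general type. For an arbitrary variety one has to count points of bounded height, and Batyrev and Manin \cite{bm} predicted the exponent.

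Let $X\subset\PP^N$ be a projective variety, $X'$ a resolution, and $L$ the pullback of a hyperplane. Put
$$a(X)=\inf\{t>0:\ K_{X'}+tL\mbox{ is big}\},$$
with $a(\mbox{point})=0$. One has $a(X)\le\dim X+1$, and $a(X)>0$ exactly when $X$ is uniruled \cite{bdpp}. For a number field $K\subset\C$, let $H_K$ be the multiplicative height relative to $K$. Thus the number of points of $\PP^N(K)$ with $H_K\le B$ grows like $B^{N+1}$.

We show that uniformity extends to every projective variety:

\begin{thm}
Assume {\rm (LV)}. Given $N,D,d\ge1$, $\alpha\ge0$ and $\varepsilon>0$, there is a constant $C$ such that the following holds for every number field $K$ of degree $\le d$ and every geometrically integral closed $X\subset\PP^N_K$ of degree $\le D$.

{\rm (i)} For all $B\ge1$, at most $CB^{\alpha+\varepsilon}$ points $x\in X(K)$ with $H_K(x)\le B$ lie outside the subvarieties $Y\subset X_\C$ with $\deg Y\le C$ and $a(Y)>\alpha$.

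{\rm (ii)} There is a hypersurface $Z\not\supset X$ of degree $\le C$ such that, for all $B\ge1$,
$$\#\{x\in X(K)\setminus Z:\ H_K(x)\le B\}\ \le\ C\,B^{a(X)+\varepsilon}.$$
\end{thm}

The main step is a bound for integral points on an arbitrary model.

\begin{thm}
Assume {\rm (LV)}. Given an open subscheme $\Omega\subset\A^n_\Z$, a finite set of primes $S$, an integer $D$ and $\varepsilon>0$, there is a constant $C$ such that the following holds. Let $Y\subset\A^n$ be the zero set of polynomials of degree $\le D$ with integer coefficients of absolute value $\le H$, where $H\ge1$. Suppose that $Y$ is geometrically irreducible of positive dimension and that $Y\cap\Omega$ is of log general type. Then $Y\cap\Omega(\Z[1/S])$ is covered by at most $CH^\varepsilon$ hypersurfaces of degree $\le C$, none of which contains $Y$.
\end{thm}

{\bf Remarks.} Both theorems are conditional, and the constants are ineffective. According to \cite[\S1.4]{turcas}, Alp\"oge announced on 7 December 2026 that he and a colleague have proved Vojta's conjecture, which implies (LV). The proofs were not released with the announcement, and we do not rely on it.

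Applied to a very ample multiple, Theorem 1(ii) gives the conjectured upper bound of \cite{bm} for every ample line bundle. (The exponent of \cite{bm} is negative for varieties of general type, where the bound follows from (LV) directly.) The closest earlier result is McKinnon's \cite{mck}, which treats a fixed variety of nonnegative Kodaira dimension, such as a K3 surface, and assumes Vojta's height inequality. Our hypothesis makes no mention of heights.

Take $\alpha=0$ in Theorem 1(i). Then curves of genus one have at most $CB^\varepsilon$ points of height $\le B$, and so do K3 surfaces away from their rational curves of degree $\le C$. For comparison, the uniform exponent for plane curves of degree $D$ over $\Q$ is $2/D+\varepsilon$ in \cite{hb}, with a small saving for positive genus in \cite{ev}.

Theorem 2 puts no restriction on the size of the points. By B\'ezout's theorem it shows that a plane curve of positive genus, degree $\le D$ and height $H$ has $O_{D,\varepsilon}(H^\varepsilon)$ integer points, as Schmidt \cite{schmidt} predicted. The curve $c_4^3-c_6^2=1728\Delta$ then shows that there are $O_\varepsilon(|\Delta|^\varepsilon)$ elliptic curves over $\Q$ with minimal discriminant $\Delta$. The uniformity theorems deduced from (LV) in \cite{stab,adt} concern only stably integral points.

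The proof uses fibered powers, as in \cite{chm,abr}, and two applications of the box principle. For Theorem 2 we express the coefficients of $Y$ through small integers $y$, and find pairs of points that are congruent modulo $y(y+1)$. These congruences make the base of the family hyperbolic. For Theorem 1 we apply about $k\,a(X)$ linear forms to $k$-tuples of primitive vectors on the cone over $X$, and show that the general fibers are of log general type. Divisibility is read as integrality on a blow-up in \cite{cz}, and Lang's conjecture is applied to sumsets in \cite{cg}.

\medskip
{\bf Preliminaries on families of varieties.} Varieties are irreducible, reduced, quasi-projective and, unless otherwise stated, over $\C$. They may be singular. The degree of a locally closed set is the sum of the degrees of the components of its closure.

{\bf Terminology:} Given a variety $W$, take a resolution of $W$ and a smooth compactification $\overline W$ of it, with simple normal crossing (snc) boundary $\Delta$. A {\em log form} on $W$ is a section of a positive multiple of $K_{\overline W}+\Delta$. The variety $W$ is {\em of log general type} if $K_{\overline W}+\Delta$ is big. Points count as being of log general type. Log forms pull back to log forms under dominant generically finite morphisms, so the source of such a morphism is of log general type if the target is. Allowing singular $V$ in (LV) does not strengthen it, since integral points of a dense open subset lift to a resolution after $S$ is enlarged.

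We use three published results.

\begin{itemize}
\item[(A)] \cite[Theorem 1.2(2)]{kp}. If $V\to T$ is dominant, and $T$ and the generic fiber are of log general type, then so is $V$.
\item[(B)] \cite[Theorem 1.2(1)]{kp}. Let $f:(Z,\Delta)\to(Y,E)$ be a surjective morphism of projective snc pairs with coefficients in $[0,1]\cap\Q$, such that $\Delta\ge f^*E$. If $K_Y+E$ is big and $K_Z+\Delta$ is big on the generic fiber, then $K_Z+\Delta$ is big.
\item[(C)] \cite[Theorem 1.8(3)]{hmx}. Let $(X,\Delta)$ be projective and snc over a smooth variety $T$, with coefficients in $[0,1]\cap\Q$. Then the volume of $K_{X_t}+\Delta_t$ is independent of $t$.
\end{itemize}

\begin{prp}
In a family of finite type, the set of parameters whose fiber is a variety of log general type is constructible. In a family of closed subvarieties of $\PP^N$, the function $a$ is constructible.
\end{prp}

{\bf Proof:} By noetherian induction it is enough to work over a dense open subset of an irreducible base. We may assume that the fibers are irreducible and that the family has a smooth compactified resolution with relative snc boundary. Now apply (C). For the second assertion take
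$$\Delta=\frac t{N+2}(H_1+\dots+H_{N+2}),$$
where the $H_i$ are pullbacks of general hyperplanes and $t\in(0,N+2]$ is rational.

\medskip
Subvarieties of bounded degree form a family of finite type. By Chevalley's theorem, the exceptional loci defined below are therefore fibers of constructible families. The closures of such fibers have bounded degree, and so are cut out by polynomials of bounded degree.

\begin{prp}
Let $e\ge1$. In a variety $W$ of log general type, the closed subvarieties of degree $\le e$ that are not of log general type have non-dense union. In a projective variety $X$, the closed subvarieties $Y$ of degree $\le e$ with $a(Y)>a(X)$ have non-dense union.
\end{prp}

{\bf Proof:} Suppose that the first union is dense. By Proposition 1 there is an irreducible family $\mathcal Y\to T$ of such subvarieties that dominates $W$. After cutting $T$ by general hyperplanes, we may assume that $\mathcal Y\to W$ is generically finite. Then $\mathcal Y$ is of log general type. A big divisor is big on a general fiber, so by adjunction the general member of the family is of log general type. This is a contradiction.

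In the second case we may also assume that $a$ has a constant value $a_0>a(X)$ on the family. Take $a(X)<t<a_0$. On a smooth projective model of $\mathcal Y$ mapping to $X'$, the divisor $K_{\mathcal Y}+tL$ is the pullback of $K_{X'}+tL$ plus an effective divisor, so it is big. Restriction to a general fiber gives $a_0\le t$, again a contradiction.

\medskip
The next result will let us vary the number field.

\begin{prp}
Let $Z\subset(\PP^N)^d$ be a closed subvariety, with projections $Y_1,\dots,Y_d$. In the Segre embedding, $a(Z)\le\max_i a(Y_i)$.
\end{prp}

{\bf Proof:} We use induction on $d$, and may assume that $d>1$ and $\dim Y_1>0$. Fix a rational $t>\max_i a(Y_i)$, and let $L_i$ be the hyperplane class of the $i$-th factor. Stein factorization and resolution give a morphism $f:Z'\to Y'$ of smooth projective varieties with connected fibers, where $Z'$ resolves $Z$ and $Y'\to Y_1$ is generically finite. The divisor $K_{Y'}+tL_1$ is big.

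A general fiber $F$ of $f$ resolves a subvariety of $(\PP^N)^{d-1}$. Its image in $Y_i$ has bounded degree and passes through a general point. By Proposition 2, the invariant $a$ of this image is at most $a(Y_i)$. By induction, $K_F+t(L_2+\dots+L_d)$ is big.

Choose an integer $q\ge t$, and represent each $tL_i$ by $t/q$ times the sum of $q$ general hyperplanes. By Bertini's theorem we obtain snc boundaries $E\sim_\Q tL_1$ on $Y'$ and $\Delta\sim_\Q t\sum L_i$ on $Z'$, with $\Delta\ge f^*E$. By (B), $K_{Z'}+t\sum L_i$ is big.

\medskip
For $X\subset\PP^N$, write $X^*\subset\A^{N+1}\setminus\{0\}$ for the affine cone without its vertex.

\begin{prp}
Let $X\subset\PP^N$ be a projective variety, and let $k,m$ be positive integers with $m>k\,a(X)$. Intersect $(X^*)^k$ with a general affine subspace of codimension $m$ in $\A^{k(N+1)}$. Then every component of the intersection is of log general type.
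\end{prp}

{\bf Proof:} On $(X')^k$, let $K_i$ and $L_i$ be the pullbacks of $K_{X'}$ and $L$ from the $i$-th factor. Let $Q$ be the bundle of lines in
$$\mathcal O\oplus L_1^{-1}\oplus\dots\oplus L_k^{-1}\ \subset\ \mathcal O^{1+k(N+1)}.$$
Let $\varphi:Q\to\PP^{k(N+1)}$ be the natural morphism, and put $\xi=\varphi^*\mathcal O(1)$. The coordinate divisors $E_0,\dots,E_k$ of $Q$ have snc sum $E$, and
$$E_0\sim\xi,\qquad E_i\sim\xi-L_i\quad(i\ge1),\qquad K_Q+E\sim\sum K_i.$$
The map $Q\setminus E\to(X^*)^k$ is a resolution. In particular $\xi$ is big. Choose a rational $t$ with $a(X)<t<m/k$. Then
$$K_Q+E+m\xi\ \sim_\Q\ \sum_{i=1}^k(K_i+tL_i)+t\sum_{i=1}^kE_i+(m-kt)\xi.$$
Both sums are $\Q$-linearly equivalent to effective divisors, so this class is big. Write it as an ample $\Q$-divisor plus an effective $\Q$-divisor $G$.

Let $W$ be the inverse image under $\varphi$ of a general linear subspace of codimension $m$. It is smooth and transverse to $E$, and none of its components lies in $G$ or in the exceptional locus of $\varphi$. Hence $K_W+E|_W=(K_Q+E+m\xi)|_W$ is big on each component.

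\begin{prp}
Given $N,D,k,m,e$, there is an integer $c$ with the following property. Let $X\subset\PP^N$ be a projective variety with $\deg X\le D$ and $k\,a(X)<m$. Then there are a linear map $g:\A^{k(N+1)}\to\A^m$ with integer entries in $[0,c]$, and a polynomial $P$ of degree $\le c$ not identically zero on $(X^*)^k$, such that $P$ vanishes on every closed subvariety of $(X^*)^k$ that has degree $\le e$, lies in a fiber of $g$, and is not of log general type.
\end{prp}

{\bf Proof:} Let $\Sigma_X$ be the set of pairs $(g,x)$, with $g$ any complex linear map, such that $x$ lies on a subvariety of this kind. These sets form a constructible family. We claim that $\Sigma_X$ is not dense in the set of all pairs $(g,x)$ with $x\in(X^*)^k$.

If $m\ge\dim(X^*)^k$, then for general $(g,x)$ the point $x$ is isolated in its fiber, and the claim follows. Otherwise the map $(g,x)\mapsto(g,gx)$ is dominant. If $\Sigma_X$ contained a dense open set, it would be dense in a component of a general fiber of this map. Propositions 4 and 2 forbid this.

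So $\Sigma_X$ lies in the zero set of a polynomial $P(g,x)$ of bounded degree $c$, where $P(\cdot,x_0)\ne0$ for some $x_0\in(X^*)^k$. Choose $g$ with integer entries in $[0,c]$ and $P(g,x_0)\ne0$.

\medskip
We now construct the variety to which (LV) will be applied. Call a family $U\to T$ {\em good} if its fibers are varieties of positive dimension and log general type, and some proper morphism $U'\to U$, with $U'$ smooth over $T$, resolves every fiber. This property is preserved by base change.

On $\A^R$, with coordinates $y_1,\dots,y_R$, put
$$\mu_l=y_l(y_l+1),\qquad \mu=\mu_1\cdots\mu_R.$$

\begin{prp}
Let $T\subset\A^R$ be a variety on which $\mu$ is not identically zero, and let $U\subset T\times\A^n$ be locally closed. Suppose that $U$ is good over a dense open $T_1\subset T$ containing every zero of $\mu$ in $T$. In the set
$$\{(y,u_1,z_1,\dots,u_R,z_R):\ y\in T,\ \ u_l\in U_y,\ \ u_l+\mu_l(y)z_l\in U_y\},$$
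let $V$ be the closure of the part lying over $T_1\cap\{\mu\ne0\}$. Then $V$ is a variety of log general type.
\end{prp}

{\bf Proof:} Put $u_l'=u_l+\mu_lz_l$. Over $T_1\cap\{\mu\ne0\}$, the coordinates $(y,u,u')$ identify $V$ with the $2R$-th fibered power of $U$, which is irreducible.

Let $T^\circ\subset T$ and $V^\circ\subset V$ be the open sets where $\mu\ne0$. A suitable subset of the $y_l$ maps $T^\circ$ dominantly and generically finitely to a power of $\A^1\setminus\{0,-1\}$. So $T^\circ$ is of log general type, and by (A) so is $V^\circ$. It is therefore enough to show that every log form $\omega$ on $V^\circ$ is a log form on $V$. That is, $\omega$ must have no pole along any prime divisor $\Gamma\subset\{\mu=0\}$ of a resolution of $V$.

Such a divisor lies over $T_1$. Choose a resolution $\widetilde T\to T_1$ on which the reduced divisor $\{\mu=0\}$ is snc. Let $\mathcal M$ be the $2R$-th fibered power of $U'\times_{T_1}\widetilde T$ over $\widetilde T$. It is smooth, and it is proper and birational over $U^{2R}_{T_1}$. We may thus assume that the resolution of $V$ maps to $\mathcal M$ over $T_1$.

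The reduced divisor $\Delta=\{\mu=0\}$ on $\mathcal M$ is snc, and its strata are unions of whole fibers of $\mathcal M\to\widetilde T$. The form $\omega$ is a section of a multiple of $K_{\mathcal M}+\Delta$.

Some $\mu_l$ vanishes on $\Gamma$. Hence $u_l=u_l'$ on the closure $\Gamma_0$ of the image of $\Gamma$ in $\mathcal M$. This equality holds on no whole fiber, because $\dim U_y>0$. So $\Gamma_0$ is not a stratum of $\Delta$. At a general point of $\Gamma_0$ we can therefore choose local coordinates $x_1,\dots,x_q,w_1,w_2,\dots$ such that $\Delta=\{x_1\cdots x_q=0\}$ and $w_1$ vanishes on $\Gamma_0$. A local generator of $K_{\mathcal M}+\Delta$ is
$$w_1\cdot\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_q}{x_q}\wedge\frac{dw_1}{w_1}\wedge dw_2\wedge\cdots.$$
Along $\Gamma$ the wedge product has at most a simple pole, and $w_1$ vanishes. So the generator is regular along $\Gamma$, and so is $\omega$.

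\medskip
{\bf Proof of Theorem 2.} We need moduli that are prime to the primes of bad reduction.

\begin{lem}
Fix $\eta,c>0$, and let $H$ be sufficiently large. Let $\delta$ and $b$ be integers with $0<|\delta|\le H^c$ and $|b|\le H^\eta$. Then $b=y-y'$ for some integers $1\le y,y'\le4H^\eta$ such that $y(y+1)y'(y'+1)$ and $\delta$ have no common prime factor $p\ge5$.
\end{lem}

{\bf Proof:} Let $w$ be the number of primes $p\ge5$ dividing $\delta$. Since $w!\le H^c$, we have $w=o(\log H)$. Let $y'$ run over the integers in $(H^\eta,3H^\eta]$, and put $y=y'+b$. Each of the $w$ primes excludes at most four residue classes. By inclusion and exclusion, at least $5^{-w}H^\eta-5^w>0$ values remain.

\medskip
{\bf Notation:} A sequence in a variety $T$ is {\em generic} if each proper closed subset of $T$ contains only finitely many of its terms. Every sequence of rational points of an affine space has a subsequence that is generic in some closed subvariety $T$: take a minimal closed set containing infinitely many terms. This $T$ is defined over $\Q$.

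Suppose that Theorem 2 fails for some $\Omega,S,D,\varepsilon$. We may assume that $2,3\in S$. For each $j\ge1$ there are then $Y_j$ and $H_j$ such that
\begin{quote}
$(*)$\quad $A_j=Y_j\cap\Omega(\Z[1/S])$ cannot be covered by $H_j^\varepsilon$ or fewer hypersurfaces of degree $\le j$ that do not contain $Y_j$.
\end{quote}
We have $H_j\to\infty$. Otherwise one variety would occur infinitely often and would have dense integral points, contrary to (LV).

Each $Y_j$ can be defined by $\binom{n+D}{n}$ of its given equations, with repetitions allowed. Their coefficients form a vector $\mathbf c_j\in\Z^r$, where $r$ is fixed. Passing to a subsequence, we assume that $(\mathbf c_j)$ is generic in some $T_0\subset\A^r$.

Consider the family of the sets $Y_{\mathbf c}\cap\Omega$ over $T_0$. By Proposition 1, and by resolving the generic fiber, it is good over a dense open set $\{\delta\ne0\}$, where $\delta$ is a polynomial with integer coefficients. For some fixed $c$ and all large $j$ we have $0<|\delta(\mathbf c_j)|\le H_j^c$.

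\begin{lem}
There are an integer $R$, a polynomial map $\Phi:\A^R\to\A^r$ over $\Z$ and, for all large $j$, points $\mathbf y_j\in\Z^R$ with positive coordinates, such that:

{\rm (a)} $\Phi(\mathbf y_j)=\mathbf c_j$;

{\rm (b)} $\mu(\mathbf y_j)$ and $\delta(\mathbf c_j)$ are coprime in $\Z[1/S]$;

{\rm (c)} $\mu_l(\mathbf y_j)^n\le H_j^\varepsilon$ for every $l$.
\end{lem}

{\bf Proof:} Put $\eta=\varepsilon/(3n)$ and $M=\lfloor H_j^\eta\rfloor$, and fix an integer $s>1/\eta$. For large $j$, each coordinate of $\mathbf c_j$ has the form $\sum_{i<s}b_iM^i$ with $|b_i|<M$. By Lemma 1, write $M$ and each of the $rs$ digits as a difference of two integers. This defines $\mathbf y_j$ and a map $\Phi$ independent of $j$, with $R=2(rs+1)$. Conditions (a) and (b) hold by construction. Condition (c) follows from $\mu_l(\mathbf y_j)\le20H_j^{2\eta}$.

\begin{lem}
For large $j$ and every $l$, there is a subset $A_{j,l}\subset A_j$, contained in one class of $\Z[1/S]^n$ modulo $\mu_l(\mathbf y_j)$, such that every polynomial of degree $\le j$ vanishing on $A_{j,l}$ vanishes on $Y_j$.
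\end{lem}

{\bf Proof:} By (c) there are at most $H_j^\varepsilon$ classes. Apply $(*)$.

\medskip
Pass to a further subsequence, so that $(\mathbf y_j)$ is generic in a closed variety $\overline T\subset\A^R$. Then $\Phi(\overline T)\subset T_0$. Put
$$T=\overline T\setminus\{\mu=\delta\circ\Phi=0\},\qquad
T_1=\overline T\cap\{\delta\circ\Phi\ne0\},\qquad
U_y=Y_{\Phi(y)}\cap\Omega.$$
Proposition 6 gives a variety $V$ of log general type. It is defined over $\Q$ and has positive dimension.

Let $\mathcal W$ be the open subscheme of $\A^{R+2Rn}$ over $\Z[1/S]$ on which all $u_l$ and $u_l+\mu_lz_l$ lie in $\Omega$, and on which $\mu$ and $\delta\circ\Phi$ do not both vanish. Then $V$ is closed in $\mathcal W_\Q$.

For large $j$, choose any $u_l,u_l'\in A_{j,l}$ for $1\le l\le R$, and put
$$z_l=(u_l'-u_l)/\mu_l(\mathbf y_j).$$
By Lemma 3 and (b), the point $(\mathbf y_j,u,z)$ belongs to $V\cap\mathcal W(\Z[1/S])$.

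These points are dense in $V$. Indeed, let a polynomial $F(y,u,u')$ vanish on all of them. For large $j$, apply Lemma 3 to one factor at a time. It shows that $F(\mathbf y_j,\cdot)$ vanishes on $Y_j^{2R}$. Since the $\mathbf y_j$ are dense in $T$, the polynomial $F$ vanishes on $V$. This contradicts (LV) and proves Theorem 2.

\medskip
{\bf Proof of Theorem 1.} We assume (LV) throughout. We first turn Theorem 2 into a count.

\begin{lem}
Given $\Omega,S,D,\varepsilon$ as in Theorem 2, there is a constant $e$ with the following property. Let $Y\subset\A^n$ be a closed set of degree $\le D$, and let $B\ge1$. Let $A\subset Y\cap\Omega(\Z[1/S])$ be a set of integer vectors with coordinates of absolute value $\le B$. Suppose that every closed subvariety of $Y\cap\Omega$ of degree $\le e$ that meets $A$ is of log general type. Then $\#A\le eB^\varepsilon$.
\end{lem}

{\bf Proof:} We use induction on $\dim Y$, for all $D$ and $\varepsilon$ at once. Dimension zero is clear. We may assume that $Y$ is irreducible, $A\ne\emptyset$ and $e\ge D$. Then $Y\cap\Omega$ is of log general type.

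If some polynomial of degree $\le D$ vanishes on $A$ but not on $Y$, we intersect $Y$ with its zero set and use induction. Otherwise $Y$ is the common zero set of the polynomials of degree $\le D$ that vanish on $A$. By Cramer's rule, this space of polynomials has a basis with integer coefficients of size $\le cB^c$, where $c=c(n,D)$.

Apply Theorem 2 with exponent $\varepsilon/(2c)$. It covers $A$ by $O(B^{\varepsilon/2})$ closed subsets of $Y$ of smaller dimension and bounded degree. Apply the induction hypothesis, with exponent $\varepsilon/2$, to each of them.

\begin{lem}
Given $N,D,\alpha,\varepsilon$, there is a constant $C$ with the following property. Let $X\subset\PP^N$ be a closed set of degree $\le D$, let $B\ge1$, and let $A\subset X\cap\PP^N(\Q)$ be a set of points of height $\le B$. Suppose that every closed subvariety $Y\subset X$ of degree $\le C$ that meets $A$ has $a(Y)\le\alpha$. Then $\#A\le CB^{\alpha+\varepsilon}$.
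\end{lem}

{\bf Proof:} Again we use induction on $\dim X$, for all $D$ at once. We may assume that $X$ is irreducible of positive dimension, $A\ne\emptyset$ and $C\ge D$. Then $a(X)\le\alpha$.

Choose an integer $k\ge2/\varepsilon$ and put $m=\lfloor k\alpha\rfloor+1$. Let $e$ be the constant of Lemma 4 for $\Omega=(\A^{N+1}_\Z\setminus\{0\})^k$, $S=\{2\}$, degree $D^k$ and exponent $1$. Let $c,g,P$ be given by Proposition 5. The numbers $e$ and $c$ depend only on $N,D,\alpha,\varepsilon$.

If a hypersurface of degree $\le c$ not containing $X$ contains at least $\#A/(4k)$ points of $A$, we conclude by induction. Suppose that there is no such hypersurface. Choose a primitive integer vector $\hat x$ for each $x\in A$, and put
$$J=4kc,\qquad \widehat A=\{2^i\hat x:\ x\in A,\ 0\le i<J\}.$$
Then $\widehat A^{\,k}\subset(X^*)^k\cap\Omega(\Z[1/2])$.

Let $f$ be a polynomial of degree $\le c$ that is not identically zero on $X^*$. One of its homogeneous parts is not identically zero on $X^*$ either. So, for all but at most a proportion $1/(4k)$ of the $x\in A$, the polynomial $\lambda\mapsto f(\lambda\hat x)$ is nonzero and has at most $c$ roots. Thus $f$ vanishes on at most a proportion $1/(4k)+c/J=1/(2k)$ of $\widehat A$.

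Now start from a point of $(X^*)^k$ where $P\ne0$. Replace its $k$ entries, one at a time, by independent random elements of $\widehat A$. At each step the probability that $P$ becomes zero is at most $1/(2k)$. Hence $P\ne0$ on at least half of $\widehat A^{\,k}$.

On these tuples $g$ takes $O(B^m)$ values. Each fiber of $g$ on the closure of $(X^*)^k$ has degree $\le D^k$. By Proposition 5 and Lemma 4, it contains at most $e\,2^JB$ of the tuples. Therefore $(\#A)^k=O(B^{m+1})$, with a constant depending only on $N,D,\alpha,\varepsilon$. Finally, $(m+1)/k\le\alpha+\varepsilon$.

\medskip
Lemma 5 does not involve the height of $X$. We can therefore use restriction of scalars with no loss from the discriminant of the field.

\begin{lem}
Let $\sigma_1,\dots,\sigma_d$ be the embeddings of a number field $K$ in $\overline\Q\subset\C$, and put $N'=(N+1)^d-1$. There is a linear automorphism $\lambda$ of $\PP^{N'}_\C$ such that, for every $x\in\PP^N(K)$, the point $\lambda(\sigma_1x\otimes\dots\otimes\sigma_dx)$ lies in $\PP^{N'}(\Q)$ and has height at most $c(N,d)\,H_K(x)$.
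\end{lem}

{\bf Proof:} The group $\mathrm{Gal}(\overline\Q/\Q)$ acts semilinearly on $\bigotimes_\sigma\overline\Q^{\,N+1}$, by conjugating the coordinates and permuting the factors. Let $\Lambda$ be the group of invariant tensors whose coordinates are algebraic integers. By Galois descent, $\Lambda$ is free of rank $N'+1$, and a basis of $\Lambda$ is a basis of the tensor product.

Give $\Lambda\otimes\mathbb R$ the maximum norm of the complex coordinates. The set of coordinates of an element of $\Lambda$ is stable under conjugation, so every nonzero element has norm $\ge1$. By reduction theory, $\Lambda$ has a basis $(e_i)$ such that
$$\max_i|t_i|\ \le\ \max_i|t_i|\,\|e_i\|\ \le\ c\,\Big\|\sum t_ie_i\Big\|$$
for all real $t_i$, where $c$ depends only on the rank.

If the coordinates of $x$ generate the fractional ideal $\mathfrak a$, then the tensor $(\mathrm N\mathfrak a)^{-1}\,\sigma_1x\otimes\dots\otimes\sigma_dx$ belongs to $\Lambda$ and has norm $H_K(x)$. So we let $\lambda$ take coordinates in the basis $(e_i)$.

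\medskip
{\bf Conclusion:} We may assume that $[K:\Q]=d$. Let $X_1\subset\PP^{N'}$ be the image of $\sigma_1X\times\dots\times\sigma_dX$ under the Segre embedding followed by $\lambda$. Its degree is bounded in terms of $N,D,d$. Let $C_1$ be the constant of Lemma 5 for $N'$, this degree bound, $\alpha$ and $\varepsilon$.

Let $A$ be the set of $x\in X(K)$ with $H_K(x)\le B$ that lie on no subvariety $Y\subset X$ with $\deg Y\le C_1$ and $a(Y)>\alpha$. Lemma 6 maps $A$ injectively to a set of rational points of $X_1$ of height $O(B)$.

Let $W\subset X_1$ be a subvariety of degree $\le C_1$ through the image of some $x\in A$. Its projection $Y_i\subset\sigma_iX$ contains $\sigma_ix$ and has degree $\le C_1$. Extend $\sigma_i$ to an automorphism of $\C$. Then $\sigma_i^{-1}Y_i$ is a subvariety of $X$ through $x$, with the same degree and the same invariant $a$ as $Y_i$. So $a(Y_i)\le\alpha$ for all $i$, and $a(W)\le\alpha$ by Proposition 3. Lemma 5 now gives $\#A=O(B^{\alpha+\varepsilon})$, which proves (i).

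For (ii), apply (i) with $\varepsilon/2$ in place of $\varepsilon$, taking for $\alpha$ the least multiple of $\varepsilon/2$ that is $\ge a(X)$. Only finitely many $\alpha$ occur, since $a(X)\le N+1$. By Proposition 2, the union of the excluded subvarieties is not dense in $X$. It varies in a constructible family, so it lies in a hypersurface of bounded degree that does not contain $X$. This completes the proof.

\medskip
{\bf Remark:} The factor $H^\varepsilon$ in Theorem 2 cannot be dropped, since rescaling a Weierstrass equation makes any finite set of affine rational points integral (see \cite{stab}). The factor $B^\varepsilon$ in Theorem 1 cannot be dropped either, as an elliptic curve of positive rank shows.

{\small
\def\refname{{\small\sc References}}
}

\end{document}
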